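\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf The finite-gap ansatz in the zero-dispersion limit of the
Korteweg--de Vries equation with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the variational problem of Lax and Levermore that governs the
zero-dispersion limit of the Korteweg--de Vries equation. The description of
this limit by Whitham's equations rests on the finite-gap ansatz: the
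minimizer should lie strictly between its two constraints on finitely many
intervals. We settle the validity of this ansatz for $C^\infty$ single-well
data. For every such datum, it holds outside a closed set of space-time points
of Hausdorff dimension zero. This set can be non-empty, but it is empty after a
generic, arbitrarily small, one-parameter deformation of the datum. We also show
that the phase boundaries form a closed set of dimension at most one, outside
which the limit is given by a smooth solution of Whitham's equations. At every
time outside a set of dimension zero, the phase boundaries are locally finite in
number. The proofs combine a smooth representation of the minimizer with a lower
bound on the difference of two minimizers.
\end{abstract}

\section{Introduction and main results}

Consider the Korteweg--de Vries equation with small dispersion,
\begin{equation}\label{kdv}
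u_t-6uu_x+\epsilon^2u_{xxx}=0,\qquad (x,t)\in\R^2,
\end{equation}
and an initial profile $u_0$ that satisfies the following hypotheses.
\begin{itemize}
\item[{\bf H1}] $u_0$ is negative and $C^\infty$, with $u_0(0)=-1$,
$u_0''(0)>0$, and $xu_0'(x)>0$ for $x\ne0$.
\item[{\bf H2}] $u_0'$ is bounded and $\int_\R|u_0|^{1/3}\,dx<\infty$.
\end{itemize}
For $0<\eta<1$, let $x_-(\eta)<0<x_+(\eta)$ be the solutions of
$u_0(x)=-\eta^2$, and set
\begin{gather*}
\varphi_\pm(\eta)=\pm\int_0^{x_\pm(\eta)}\frac{\eta\,dx}{\sqrt{-u_0(x)-\eta^2}},
\qquad \varphi=\varphi_++\varphi_-,\\
\theta(\eta)=\eta x_+(\eta)+\int_{x_+(\eta)}^\infty
\Bigl(\eta-\sqrt{\eta^2+u_0(x)}\Bigr)dx .
\end{gather*}
Write $(f,g)=\int_0^1fg\,d\eta$ and
\[
Lf(z)=\frac1\pi\int_0^1\log\Bigl|\frac{z-\mu}{z+\mu}\Bigr|\,f(\mu)\,d\mu,
\qquad z\in\C .
\]
Given an odd real polynomial $p$, let $\psi_p$ be the unique minimizer in
\begin{equation}\label{LL}
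Q^*(p)=\min_{0\le\psi\le\varphi}
\Bigl\{\frac4\pi(p-\theta,\psi)-\frac2\pi(L\psi,\psi)\Bigr\}.
\end{equation}
Equation \eqref{kdv} corresponds to $p_{x,t}(\eta)=x\eta-4t\eta^3$. Indeed,
let $u_\epsilon$ solve \eqref{kdv}, starting from the reflectionless potential
built from the WKB scattering data of $u_0$. {\sc Lax and Levermore}
\cite{LL83} proved that $u_\epsilon(\cdot,0)\to u_0$ in $L^2$, and that
$u_\epsilon$ converges weakly, as $\epsilon\to0$, to
\[
\bar u(x,t)=\partial_x^2\,Q^*(p_{x,t}).
\]
All of our results are statements about the problem \eqref{LL}.

We shall see that $\psi_p$ is continuous on $(0,1)$. The components of the open
set
\[
I_p=\{\eta\in(0,1):0<\psi_p(\eta)<\varphi(\eta)\}
\]
are called \emph{bands}. The \emph{finite-gap ansatz} at $(x,t)$ is the assertion
that $I_{p_{x,t}}$ has finitely many components. Suppose that, in some region of
space-time,
\begin{equation}\label{bands}
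I_{p_{x,t}}=(0,\beta_0)\cup(\beta_1,\beta_2)\cup\dots\cup
(\beta_{2g-1},\beta_{2g}),\qquad 0<\beta_0<\dots<\beta_{2g}<1,
\end{equation}
with smooth functions $\beta_i$. Under an assumption of this kind, it is shown
in \cite{LL83} that the $\beta_i$ obey the $g$-phase Whitham equations of
{\sc Flaschka, Forest and McLaughlin} \cite{FFM80}:
\begin{equation}\label{whitham}
\partial_t\beta_i=\frac{R_3(\beta_i)}{R_1(\beta_i)}\,\partial_x\beta_i,
\qquad i=0,\dots,2g .
\end{equation}
Here $R_1,R_3$ are the odd polynomials for which
$\Omega_j(z)=R_j(z)\prod_i(z^2-\beta_i^2)^{-1/2}$ satisfies
\begin{equation}\label{Omega}
\Omega_1=1+O(z^{-2}),\quad \Omega_3=-12z^2+O(z^{-2}),\quad
\int_{\beta_{2l-2}}^{\beta_{2l-1}}\Omega_j\,d\eta=0\quad(1\le l\le g).
\end{equation}
The purpose of this paper is to decide when the ansatz is true.

For real analytic external fields, finiteness of the number of intervals goes back
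to {\sc Deift, Kriecherbauer and McLaughlin} \cite{DKM98}. Analytic data are
also the setting of the asymptotic analysis of \eqref{kdv} by {\sc Deift,
Venakides and Zhou} \cite{DVZ97}, and of the genericity theorem of {\sc Kuijlaars
and McLaughlin} \cite{KM00} for equilibrium measures. {\sc Tian} \cite{T93} and
{\sc Grava and Tian} \cite{GT02} control the number of phases under sign
conditions on higher derivatives of the inverse of the datum. For the parallel
problem attached to the Toda lattice, {\sc Kuijlaars} \cite{K00} proved the
ansatz for analytic spectral data and showed that it can fail for $C^\infty$
data.

Without analyticity or sign conditions, the closest results known to us are
those of {\sc Fern\'andez-Real and Ros-Oton} \cite{FR21} on the Signorini problem
and of {\sc Colombo and Figalli} \cite{CF24} on equilibrium measures. They give
regularity for almost every member of a monotone one-parameter family. In our
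setting, a statement of that type would concern almost every $x$ at a fixed time.
It would not provide a single time at which the ansatz holds for all $x$. The
main difficulty is that two minimizers are in general not ordered.

\begin{thm}\label{t1}
Assume {\bf H1} and {\bf H2}. There are closed sets $\cE\subset\Sigma\subset\R^2$
with the following properties.
\begin{itemize}
\item[\textnormal{(a)}] Every bounded subset of $\cE$ has Minkowski dimension
zero. On $\R^2\setminus\cE$, the number of bands is finite and locally bounded.
\item[\textnormal{(b)}] The set $\Sigma\setminus\cE$ is covered by countably many
Lipschitz graphs $x=\gamma(t)$, and each of its points is isolated in the
corresponding time slice of $\Sigma$. In particular, $\Sigma$ has Hausdorff
dimension at most one.
\item[\textnormal{(c)}] On each component of $\R^2\setminus\Sigma$, the bands
have the form \eqref{bands} with a fixed $g$, the functions
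$\beta_0,\dots,\beta_{2g}$ and $\bar u$ are $C^\infty$, and \eqref{whitham}
holds.
\end{itemize}
\end{thm}

Let us call a time $t$ \emph{tame} if the number of bands is a locally bounded
function of $x\in\R$ and the set $\{x:(x,t)\in\Sigma\}$ is locally finite.

\begin{cor}\label{c1}
Assume {\bf H1} and {\bf H2}. Every time outside a set of Hausdorff dimension
zero is tame.
\end{cor}

A second consequence is a dispersive counterpart of the theorem of
{\sc Schaeffer} \cite{S73} on the piecewise smoothness of generic entropy
solutions. For small $|s|$, define a deformation $u_0^s$ of $u_0$ by
\[
u_0^s\bigl(x+s(1+u_0(x))^2\bigr)=u_0(x),\qquad x\in\R .
\]

\begin{cor}\label{c2}
Assume {\bf H1} and {\bf H2}. There is $s_0>0$ such that $u_0^s$ satisfies
{\bf H1} and {\bf H2} for $|s|<s_0$. For all such $s$ outside a set of Hausdorff
dimension zero, the set $\cE$ associated with $u_0^s$ is empty. For these data,
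the finite-gap ansatz holds at every $(x,t)$ and every time is tame.
\end{cor}

The exceptional set in Theorem \ref{t1} cannot be dispensed with.

\begin{prop}\label{ex}
There are a datum satisfying {\bf H1} and {\bf H2}, and a point $(x,t)$ with
$t>0$, at which the number of bands is infinite.
\end{prop}

We now state the technical result behind Theorem \ref{t1}. Fix $n\ge5$, and let
$\cP$ be the space of odd real polynomials of degree at most $n$, with any norm
$\|\cdot\|$. Put $\rho=\sqrt{1-\eta^2}$ and $\C_+=\{\Im z>0\}$. For $p\in\cP$,
let $m_p=\psi_p-\varphi_+$, extended as an odd function to $(-1,1)$, and define
\begin{equation}\label{Vomega}
V_p(z)=\Re p(z)-Lm_p(z),\qquad
\omega_p(z)=p'(z)-\frac1\pi\int_{-1}^1\frac{m_p(\mu)}{z-\mu}\,d\mu .
\end{equation}
We write $z=\eta+iy$, and $V_p'$ for the derivative along $\R$. A $C^\infty$
function on an open subset of $\C$ is \emph{almost analytic} if its
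$\bar\partial$-derivative vanishes to infinite order on $\R$. Its Taylor series
at a real point $\eta_0$ is then a power series in $z-\eta_0$.

\begin{thm}\label{t2}
Assume {\bf H1} and {\bf H2}.
\begin{itemize}
\item[\textnormal{(a)}] There is a continuous map $p\mapsto Y_p$ from $\cP$ to
$C^\infty((0,1])$ such that
\begin{equation}\label{Y}
Y_p=\rho\,\cosh(\pi V_p'/\varphi)\,\cos(\pi\psi_p/\varphi)
\qquad\text{a.e.\ on }(0,1).
\end{equation}
The function $\psi_p$ has a continuous version on $(0,1)$, and
\[
I_p=\{Z_p>0\},\qquad\text{where } Z_p(\eta)=1-\eta^2-Y_p(\eta)^2 .
\]
\item[\textnormal{(b)}] Let $\eta_0\in(0,1)$ and $Z_{p_0}(\eta_0)=0$. Put
$\sigma=1$ if $\psi_{p_0}(\eta_0)=0$, and $\sigma=-1$ if
$\psi_{p_0}(\eta_0)=\varphi(\eta_0)$. There are a disc $B$ centered at $\eta_0$
and a function $\chi$ on $B\cap\C_+$ such that, for all $p$ near $p_0$, the
function $w_p=\sigma\omega_p+\chi$ extends continuously to $B\cap\R$, where
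\begin{equation}\label{w}
\Re w_p=\sigma V_p',\qquad \Im w_p\ge0,\qquad V_p\,\Im w_p=0 .
\end{equation}
Moreover, $w_p^2$ has an almost analytic extension to $B$, which depends
continuously on $p$ in $C^\infty(B)$. On $B\cap\R$ it is real, and it vanishes
at each point to the same order as $Z_p$.
\item[\textnormal{(c)}] There is $c>0$ with the following property. If
$p,q\in\cP$ and $F$ is holomorphic in $\C_+$ with $\Re F=V_p-V_q$, then for all
$\eta\in[0,1]$ and $\delta\in(0,1]$,
\begin{equation}\label{two}
\max_{|z-\eta-i\delta|=\delta/2}|F(z)|\ \ge\ c\,\delta^{4n+1}\,\|p-q\| .
\end{equation}
\end{itemize}
\end{thm}

Thus the bands are the intervals over which the graph of one smooth function lies
inside the unit disc. Infinitely many bands require a contact of infinite order
with the circle, and \eqref{two} shows that such contacts are very rare. Parts
(a) and (b) are established in Section \ref{sec3}, and part (c) in Section
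\ref{sec4}.

\begin{remark}
Passing to a function of the Cauchy transform that has no jump across the axis
is a known device. The square is used in \cite{DKM98}, and sums of exponentials
are used for constrained problems with analytic data in \cite{BGG17}. Bounding a
set of exceptional parameters by playing a high order of vanishing against a
lower bound on differences of solutions is an idea that we take from {\sc
Figalli, Ros-Oton and Serra} \cite{FRS20} and from \cite{FR21}, where the
solutions are ordered. The bound \eqref{two} needs no ordering, and no
information on the number of bands.
\end{remark}

\section{Proof of the main results (assuming Theorem \ref{t2})}\label{sec2}

We begin with some facts about \eqref{LL}. Up to and including Lemma \ref{comp},
Theorem \ref{t2} is not used.

By Lemma \ref{data}, $\varphi\in L^{3/2}(0,1)$ and $\theta=-L\varphi_+$. Let
$f\in L^{3/2}(0,1)$, extended as an odd function that vanishes outside $[-1,1]$.
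Then $Lf$ is continuous on $\C$, and it vanishes on $i\R$ and at infinity. Its
Laplacian is the measure $2f\,d\eta$ on the real axis, and its normal derivative
from above equals $f$ almost everywhere. Furthermore,
\[
\|f\|_*^2:=-(Lf,f)=c_0\int_\R|\hat f(\xi)|^2\,|\xi|^{-1}d\xi,\qquad c_0>0 .
\]
By Plancherel's identity, for every odd $h\in C^1([-1,1])$,
\begin{equation}\label{dual}
|(h,f)|\le C\|h\|_{C^1}\|f\|_* .
\end{equation}

The functional in \eqref{LL} is therefore strictly convex. It is weakly
continuous on the admissible set, which is weakly compact in $L^{3/2}$, so there
is a unique minimizer. Since $V_p=p-\theta-L\psi_p$ on $(0,1)$, the minimizer is
characterized among admissible functions by
\begin{equation}\label{EL}
\psi_p=0\ \text{ a.e.\ on }\{V_p>0\},\qquad
\psi_p=\varphi\ \text{ a.e.\ on }\{V_p<0\}.
\end{equation}
We have $V_p(\bar z)=V_p(z)=-V_p(-z)$, and
$\omega_p=\partial_\eta V_p-i\partial_yV_p$ in $\C_+$. By the $L^{3/2}$ theory of
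the Hilbert transform, $V_p$ is locally absolutely continuous on $\R$, and
$\omega_p$ has boundary values $V_p'+im_p$ almost everywhere.

\subsection{Comparison of two minimizers}

\begin{lem}\label{sub}
Let $p,q\in\cP$ and $D=V_p-V_q$. Then $D\cdot(m_p-m_q)\le0$ a.e.\ on $[-1,1]$,
and $|D|$ is subharmonic in $\C$. Moreover,
\begin{equation}\label{far}
|D(z)-\Re(p-q)(z)|\le C\|p-q\|/|z|\ \text{ if }|z|\ge2,\qquad
|D(z)|\le C\|p-q\|\ \text{ if }|z|\le2 .
\end{equation}
\end{lem}

\begin{proof}
If $D(\eta)>0$ with $\eta\in(0,1)$, then $V_p(\eta)>0$ or $V_q(\eta)<0$. By
\eqref{EL}, $\psi_p\le\psi_q$ at almost all such points. The first claim follows
by symmetry. Hence $|D|$ is subharmonic where it is positive, and so everywhere.

Let $f=m_p-m_q$. Since $-Lf=D-(p-q)$ on $(0,1)$, we get
$\|f\|_*^2\le-(p-q,f)$. By \eqref{dual}, $\|f\|_*\le C\|p-q\|$. Apply
\eqref{dual} again to $h(\mu)=\log|(z-\mu)/(z+\mu)|$, whose $C^1$-norm is at most
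$C/|z|$ for $|z|\ge2$. This gives the first bound in \eqref{far}. The second
follows from the maximum principle.
\end{proof}

Let $T_j$ denote the Chebyshev polynomials.

\begin{lem}\label{comp}
Write $p-q=\sum_jc_jT_j$, and suppose that $G=\rho^{-1}\sum_jjc_jT_j$ is
non-negative on $(0,1)$. Then $V_p-V_q=h+e$, where
\[
h=-L(m_p-m_q+G)\ge0\ \text{ on }\{\Re z\ge0\},\qquad
e=\Re(p-q)+LG=0\ \text{ on }[-1,1].
\]
\end{lem}

\begin{proof}
The function $e$ vanishes on $[-1,1]$ by \eqref{cheb}. On $\{h<0\}\cap(0,1)$ we
thus have $V_p<V_q$, and so $m_p\ge m_q$ almost everywhere. Therefore $h$ is
superharmonic on the part of the right half-plane where it is negative. As $h$
vanishes on $i\R$ and at infinity, this part is empty.
\end{proof}

\begin{lem}\label{origin}
For each bounded subset of $\cP$, there is $\eta_1>0$ such that
$(0,\eta_1)\subset I_p$ for all $p$ in this subset.
\end{lem}

\begin{proof}
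For odd $j$, $|T_j(\eta)|\le j\eta$ on $[0,1]$. So, if $a$ is large, Lemma
\ref{comp} applies to the pairs $(p_{a,0},p)$ and $(p,p_{-a,0})$. It gives
$V_{p_{-a,0}}\le V_p\le V_{p_{a,0}}$ on $(0,1)$. By Lemma \ref{data}(c), there
is an interval $(0,\eta_1)$ on which the two outer functions vanish and the two
corresponding minimizers lie strictly between $0$ and $\varphi$. For either
pair, the non-negative function $h$ vanishes on this interval, so its normal
derivative is non-negative there. This yields
$\psi_{p_{a,0}}\le\psi_p\le\psi_{p_{-a,0}}$ on $(0,\eta_1)$.
\end{proof}

\begin{lem}\label{hopf}
Let $\eta_0\in(0,1)$. There are a disc $B$ centered at $\eta_0$ and $c>0$ with
the following property. If $p-q=p_{a,\tau}$ with $a>0$ and $a\ge7|\tau|$, then
\[
V_p-V_q\ge c\,a\,y\ \text{ in }B\cap\C_+,\qquad\text{and}\qquad V_p(1)>V_q(1).
\]
\end{lem}

\begin{proof}
In Lemma \ref{comp}, we now have
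\[
G=\frac\eta\rho\,(a+6\tau-12\tau\eta^2)\ge\frac{a\eta}{7\rho},\qquad
e=\Re\bigl[\sqrt{z^2-1}\,(a-2\tau-4\tau z^2)\bigr],
\]
where $\sqrt{z^2-1}\sim z$ at infinity. Indeed, both sides of the second formula
are harmonic off $[-1,1]$, vanish on it, and equal $\Re(p-q)+o(1)$ at infinity.
Near $\eta_0$, the normal derivative of $e$ is $G$, and its second derivatives in
$\C_+$ are $O(a)$. This proves the first inequality.

As $\eta\downarrow1$, we have $(V_p-V_q)(\eta)\ge e(\eta)\ge c\,a\sqrt{\eta-1}$.
On the other hand, $m_p$ and $m_q$ are bounded near $1$, so
$(V_p-V_q)(\eta)-(V_p-V_q)(1)=O((\eta-1)|\log(\eta-1)|)$. Hence
$V_p(1)>V_q(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}(a)}

We say that $\eta\in(0,1]$ is a \emph{tangency} for $p$ if
\[
V_p(\eta)=Z_p(\eta)=Z_p'(\eta)=0 .
\]
A tangency is \emph{flat} if $Z_p$ vanishes there to infinite order. The point
$1$ is never a tangency, because $Z_p(1)=0$ forces $Y_p(1)=0$ and $Z_p'(1)=-2$.
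By Lemma \ref{origin}, there is no tangency near $0$. Since $V_p$ and $Z_p$
depend continuously on $p$, we obtain, for every compact $K\subset\cP$:
\begin{equation}\label{cpt}
\{(p,\eta):p\in K,\ \eta\text{ is a tangency for }p\}
\text{ is a compact subset of }K\times(0,1).
\end{equation}
The same is true for flat tangencies. In particular, the set $\cF$ of those
$p\in\cP$ that have a flat tangency is closed.

\begin{prop}\label{flat}
Bounded subsets of $\cF$ have Minkowski dimension zero. The number of components
of $I_p$ is locally bounded on $\cP\setminus\cF$.
\end{prop}

\begin{proof}
By compactness, it suffices to consider pairs $(p,\eta)$, with $\eta$ a flat
tangency for $p$, that lie in a small neighborhood of one such pair
$(p_0,\eta_0)$. We may then use Theorem \ref{t2}(b). Let $(p,\eta)$ and
$(q,\eta')$ be two of these pairs, with $|\eta-\eta'|\le\delta$ and $\delta$
small. Fix an integer $M>4n+1$.

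The Taylor series of $w_p^2$ at $\eta$ and of $w_q^2$ at $\eta'$ vanish, and the
derivatives of these functions are bounded uniformly. Therefore
\[
|w_p|+|w_q|\le C_M\delta^M\qquad\text{on }\{|z-\eta|\le2\delta,\ \Im z\ge0\}.
\]
On this half-disc, $|\omega_p-\omega_q|=|w_p-w_q|\le C_M\delta^M$. Also,
$V_p(\eta)=V_q(\eta')=0$, and \eqref{w} gives $|V_q(\eta)|\le C_M\delta^M$. Let
$F$ be the primitive of $\omega_p-\omega_q$ with $F(\eta)=-V_q(\eta)$. Then
$\Re F=V_p-V_q$, and $|F|\le C_M\delta^M$ on the half-disc. By \eqref{two},
\[
\|p-q\|\le C_M\,\delta^{M-4n-1}.
\]
Divide $(0,1)$ into $O(1/\delta)$ intervals of length $\delta$. The polynomials
under consideration are then covered by $O(1/\delta)$ sets of diameter
$C_M\delta^{M-4n-1}$. Their upper Minkowski dimension is at most $1/(M-4n-1)$,
and $M$ is arbitrary.

Now let $p_0\notin\cF$, and take $\eta_1$ from Lemma \ref{origin}. Every band
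except the first has its left endpoint in
\[
A_p=\{\eta\in[\eta_1,1]:V_p(\eta)=Z_p(\eta)=0\}.
\]
The compact set $A_{p_0}$ consists of zeros of $Z_{p_0}$ of finite order, so it
is finite. For $p$ near $p_0$, $A_p$ lies in a small neighborhood of $A_{p_0}$.
Near a zero of $Z_{p_0}$ of order $k$, the function $Z_p^{(k)}$ does not vanish,
so $Z_p$ has at most $k$ zeros there. This bounds the cardinality of $A_p$.
\end{proof}

Theorem \ref{t1}(a) follows, with $\cE=\{(x,t):p_{x,t}\in\cF\}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t1}(b)}

Let $\Sigma$ be the set of $(x,t)$ such that $p_{x,t}$ has a tangency or
$V_{p_{x,t}}(1)=0$. It contains $\cE$, and it is closed by \eqref{cpt}.

\begin{prop}\label{cone}
Let $(x_0,t_0)\notin\cE$. Every point $(x,t)\in\Sigma\setminus\{(x_0,t_0)\}$ that
is close enough to $(x_0,t_0)$ satisfies $|x-x_0|<7|t-t_0|$.
\end{prop}

\begin{proof}
Suppose that points $(x_j,t_j)\in\Sigma$, $j\ge1$, converge to $(x_0,t_0)$, with
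$x_j\ne x_0$ and $|x_j-x_0|\ge7|t_j-t_0|$. Write $p_j=p_{x_j,t_j}$ and
$V_j=V_{p_j}$ for $j\ge0$. For large $j$ we have $V_j(1)\ne0$, by continuity if
$V_0(1)\neq0$ and by Lemma \ref{hopf} otherwise. So $p_j$ has a tangency
$\eta_j$.

We pass to subsequences freely. By \eqref{cpt}, $\eta_j\to\eta_0$, where $\eta_0$
is a tangency for $p_0$. Let $k\ge2$ be the order of vanishing of $Z_{p_0}$ at
$\eta_0$, which is finite. Take $\sigma$ and $w_j=w_{p_j}$ from Theorem
\ref{t2}(b). By Lemma \ref{hopf}, in a fixed half-disc centered at $\eta_0$,
\begin{equation}\label{sign}
V_j-V_0\ \text{ has a fixed sign, and }\ |V_j-V_0|\ge c\,|x_j-x_0|\,y .
\end{equation}

\medskip\noindent\emph{Step 1: rescaling.} By Taylor's formula, uniformly in $j$,
\[
w_j^2(\eta_0+z)=\sum_{l=0}^kc_{j,l}z^l+O(|z|^{k+1}).
\]
The coefficients are real, $c_{j,k}\to c_*\ne0$, and $c_{j,l}\to0$ for $l<k$. Set
\[
\delta_j=\max\Bigl\{|\eta_j-\eta_0|,\ \max_{l<k}|c_{j,l}|^{1/(k-l)}\Bigr\}.
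\]
If $\delta_j=0$, then $V_j(\eta_0)=V_0(\eta_0)=0$ and
$w_j-w_0=O(|z-\eta_0|)$. Then $V_j-V_0=O(|z-\eta_0|^2)$, contrary to
\eqref{sign}. So $0<\delta_j\to0$.

Let $W_j(z)=\delta_j^{-k/2}w_j(\eta_0+\delta_jz)$ and
$b=\lim(\eta_j-\eta_0)/\delta_j$. The functions $W_j^2$ converge, locally in
$C^1$, to a real polynomial $P$ with leading term $c_*z^k$. We have
\[
P(b)=P'(b)=0,\qquad P\ne c_*z^k .
\]
The last assertion holds because either $|b|=1$, or some lower coefficient of $P$
has modulus one. The $W_j$ are continuous square roots of a locally
equicontinuous family, so they are locally equicontinuous. They converge locally
uniformly on $\overline{\C}_+$ to a continuous function $W$ with $W^2=P$, and $W$
is holomorphic in $\C_+$. The same rescalings of $w_0$ converge to a branch $W_*$
of $(c_*z^k)^{1/2}$.

Since $V_j(\eta_j)=0$, it follows from \eqref{w} that, for real $\xi$,
\[
\delta_j^{-k/2-1}\sigma V_j(\eta_0+\delta_j\xi)\ \longrightarrow\
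v(\xi):=\int_b^\xi\Re W,
\]
and that
\begin{equation}\label{limsig}
\Im W\ge0\quad\text{and}\quad v\,\Im W=0\qquad\text{on }\R .
\end{equation}
Likewise, $\delta_j^{-k/2-1}\sigma(V_j-V_0)(\eta_0+\delta_jz)$ converges to
$\Re F$, where $F'=W-W_*$. By \eqref{sign}, $\Re F$ does not change sign in
$\C_+$.

\medskip\noindent\emph{Step 2: a bound on a degree.} For large $|z|$, $F'$ is the
product of $W_*$ and a non-zero convergent power series in $1/z$ with real
coefficients. Its leading term is thus a multiple of $z^\gamma$, where
$\gamma-k/2$ is an integer. Harnack's inequality for $\Re F$ shows that $F'(iy)$
is bounded for $y\ge1$. Hence $\gamma\le0$, and $\gamma\le-1/2$ if $k$ is odd. If
$k$ is even and $c_*>0$, then $\gamma\le-1$. Otherwise we would have
$\Re F=\lambda\Re z+o(|z|)$ with a real $\lambda\ne0$, and $\Re F$ would change
sign.

Write $P=A^2N$, where $A,N$ are real polynomials and $N$ has simple zeros. These
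zeros are real, because $P$ has a holomorphic square root in $\C_+$. Thus
$W=A\sqrt N$ for a branch of $\sqrt N$ on $\overline{\C}_+$. Define
\begin{equation}\label{S}
S=z(2A'N+AN')-kAN .
\end{equation}
Then $AS=zP'-kP\ne0$, and
\begin{equation}\label{S2}
\frac{S}{2\sqrt N}=zW'-\frac k2W=zF''-\frac k2F'=O(|z|^\gamma).
\end{equation}
So $0\le\deg S\le d/2+\gamma$, where $d=\deg N$.

Call the components of $\{\xi\in\R:N(\xi)>0\}$ \emph{gaps}. The whole line is not
a gap, since that would mean $d=0$ and $\gamma\le-1$. The number $\ell$ of
bounded gaps is $(d-1)/2$ if $k$ is odd, $d/2$ if $k$ is even and $c_*<0$, and
$d/2-1$ if $k$ is even and $c_*>0$. In all cases, $\deg S\le\ell$.

\medskip\noindent\emph{Step 3: counting zeros.} On a gap, $W$ is real. By
\eqref{S2}, the function
\[
H(\xi)=\xi W(\xi)-(k/2+1)\,v(\xi)
\]
has derivative $S/(2\sqrt N)$ there. At a finite endpoint of a gap we have $W=0$.
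We also have $v=0$, by \eqref{limsig} on the other side of this endpoint. So $H$
vanishes there, and Rolle's theorem gives a zero of $S$ in every bounded gap.

The point $b$ provides one more zero. Note that $A(b)=0$ and $H(b)=0$. If
$N(b)>0$, then $b$ is an additional zero of $H$ inside a gap, and we apply
Rolle's theorem once more. If $N(b)=0$, then $S(b)=0$ by \eqref{S}. If $N(b)<0$,
then $A$ does not change sign at $b$, because $\Im W\ge0$. Then $A'(b)=0$, and
again $S(b)=0$. The non-zero polynomial $S$ therefore has $\ell+1$ distinct
zeros, which contradicts Step 2.
\end{proof}

By Proposition \ref{cone}, each point of $\Sigma\setminus\cE$ is isolated in its
time slice of $\Sigma$. Let $\Sigma_j$ be the set of points of
$\Sigma\setminus\cE$ for which the conclusion of the proposition holds within
distance $1/j$. A subset of $\Sigma_j$ of diameter less than $1/j$ lies on the
graph of a $7$-Lipschitz function of $t$. Countably many such subsets cover
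$\Sigma\setminus\cE$, and Theorem \ref{t1}(b) is proved. \hfill$\Box$

\subsection{Proof of Theorem \ref{t1}(c)}

We first observe that, on $(0,1)$,
\begin{equation}\label{incl}
\{Z_p>0\}\subset\{V_p=0\}\subset\{Z_p\ge0\}.
\end{equation}
The first inclusion follows from \eqref{EL}. For the second, suppose that
$V_p(\eta)=0$ and $Z_p(\eta)<0$. Near $\eta$, either $\psi_p\equiv0$ or
$\psi_p\equiv\varphi$. So $m_p$ and $V_p|_\R$ are smooth there, and $V_p$ does
not change sign. Then $V_p'(\eta)=0$, and \eqref{Y} gives $Z_p(\eta)=0$, a
contradiction.

Let $p=p_{x,t}$ with $(x,t)\notin\Sigma$. The zeros of $Z_p$ in $\{V_p=0\}$ are
simple, and $V_p(1)\ne0$. By \eqref{incl} and Lemma \ref{origin}, $I_p$ has the
form \eqref{bands}, and its closure is the zero set of $V_p$ in $[0,1]$. Since
$V_p$, $Z_p$ and $Z_p'$ are continuous in $p$, the integer $g$ is locally constant
and the $\beta_i$ are continuous. Let $K_p=\overline{I_p}\cup(-\overline{I_p})$.

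The conditions \eqref{Omega} determine $R_1$ and $R_3$. Indeed, a solution of the
homogeneous conditions is $z$ times a polynomial of degree less than $g$ in
$z^2$. It has a zero in each of the $g$ intervals $(\beta_{2l-2},\beta_{2l-1})$,
and so it vanishes. It follows that $R_1,R_3$ depend analytically on the
$\beta_i$. The same count shows that $R_1(\beta_i)\neq0$.

Let $r_1(z)=z$, $r_3(z)=-4z^3$, and $U_h=(V_{p+hr_j}-V_p)/h$. By \eqref{far}, the
$U_h$ are locally bounded and $U_h-\Re r_j=O(1/|z|)$, uniformly in $h$. They are
harmonic off $K_p\cup K_{p+hr_j}$, and they vanish on $K_p\cap K_{p+hr_j}$. Any
limit $U$ as $h\to0$ is locally bounded and harmonic off $K_p$. It vanishes
continuously on $K_p$, except perhaps at the endpoints, and $U-\Re r_j\to0$ at
infinity. By the extended maximum principle, there is only one such function,
and \eqref{Omega} shows that it equals $\Re\int_0^z\Omega_j$ in $\C_+$.
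Consequently,
\begin{equation}\label{dw}
\partial_x\omega_{p_{x,t}}=\Omega_1,\qquad
\partial_t\omega_{p_{x,t}}=\Omega_3\qquad\text{in }\C_+ .
\end{equation}

Apply Theorem \ref{t2}(b) near $\beta_i$, and write
$w^2=w_{p_{x,t}}^2=(z-\beta_i)\Gamma$. The function $\Gamma$ is continuous and
does not vanish near $\beta_i$, and $\sqrt\Gamma=w/\sqrt{z-\beta_i}$ is a
continuous branch of its square root. By \eqref{dw},
\begin{equation}\label{ode}
\partial_x(w^2)=\sqrt\Gamma\,\Lambda_1,\qquad
\partial_t(w^2)=\sqrt\Gamma\,\Lambda_3,\qquad
\Lambda_j=2\sigma\sqrt{z-\beta_i}\;\Omega_j .
\end{equation}
Here $\Lambda_j$ is analytic in $z$ near $\beta_i$ and in
$\beta_0,\dots,\beta_{2g}$. Integrating in $(x,t)$ and letting $y\to0$, we see
that \eqref{ode} also holds on a real interval $J_i$ around $\beta_i$. On this
interval, $\Gamma(\eta)=\int_0^1(w^2)'(\beta_i+s(\eta-\beta_i))\,ds$.

Suppose that the map $(x,t)\mapsto w^2\in C^\infty(J_i)$ is of class $C^l$ for
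every $i$. This is true for $l=0$. The $\beta_i$ are simple zeros, so they are
$C^l$, and so are the right-hand sides in \eqref{ode}. The maps are then
$C^{l+1}$. By induction, the $\beta_i$ are $C^\infty$. Differentiating
$w^2(\beta_i)=0$ gives
\[
\partial_x\beta_i=-(\Lambda_1/\sqrt\Gamma)(\beta_i),\qquad
\partial_t\beta_i=-(\Lambda_3/\sqrt\Gamma)(\beta_i),
\]
which implies \eqref{whitham}.

Finally, $\partial_xQ^*(p_{x,t})=\frac4\pi(\eta,\psi_{p_{x,t}})$, because the
right-hand side is continuous and is a supergradient of the concave function
$x\mapsto Q^*(p_{x,t})$. Comparing the coefficients of $z^{-2}$ in \eqref{dw}, we
find that $\Omega_1=1-\frac12\bar u\,z^{-2}+O(z^{-4})$. So $\bar u$ is $C^\infty$
off $\Sigma$. \hfill$\Box$

\subsection{Proof of Corollaries \ref{c1}, \ref{c2} and Proposition \ref{ex}}

We use the functions $X$ and $\Phi$ of Lemma \ref{data}.

\begin{proof}[Proof of Corollary \ref{c1}]
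The projection of $\cE$ on the time axis has Hausdorff dimension zero. At any
other time, the number of bands is locally bounded, and the slice of $\Sigma$ is
closed and discrete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The datum $u_0^s$ corresponds to the function $X(\nu)+s\nu^4$. Since
$\inf X'>0$, it satisfies {\bf H1} and {\bf H2} for small $|s|$. The deformation
adds $\frac83s\rho^3$ to $\Phi(\rho)$. So it does not change $\varphi$, and it
adds $s\,r$ to $\theta=-L\varphi_+$, where $r=-\frac83L(\eta\rho^3)$. As
$\eta\rho^3=\eta(1-\eta^2)^2/\rho$, formula \eqref{cheb} shows that $r$ is, on
$(0,1)$, an odd polynomial of degree exactly five.

The problem \eqref{LL} for $u_0^s$ at $(x,t)$ is thus the problem for $u_0$ with
$p=p_{x,t}-sr$. The two problems have the same $\psi$, $V$ and $Z$ on $(0,1)$.
The linear map $(x,t,s)\mapsto p_{x,t}-sr$ is injective. By Proposition
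\ref{flat}, the preimage of $\cF$ has Hausdorff dimension zero, and so does its
projection on the $s$-axis. For all other $s$, the set $\cE$ is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ex}]
Choose $v\in C_c^\infty((0,1))$ with $v\ge0$, whose support consists of infinitely
many disjoint intervals and their single limit point. Its odd extension is
$\sum_{j\text{ odd}}c_jT_j$, with rapidly decreasing $c_j$. Let
$\lambda=\sum jc_j$. The function $\sum jc_jT_j-\lambda\eta$ is smooth and odd,
and it vanishes at $\pm1$. So it equals $\eta\rho^2e_1(\rho)$ with
$e_1\in C^\infty([0,1])$. Set $m=-\eta\rho(1-e_1(\rho))$. Since
$\eta\rho=(T_1-T_3)/(4\rho)$, formula \eqref{cheb} gives
\begin{equation}\label{exV}
p_{x,t}-Lm=v\ \text{ on }(0,1),\qquad\text{for }
(x,t)=(\tfrac12+\lambda,\tfrac1{12}).
\end{equation}

Let $e_2\in C^\infty([0,1])$ be non-negative, with zero set
$E=\rho(\operatorname{supp}v)$, and put
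\[
\Phi_0(\rho)=\rho\,(1-e_1(\rho))+e_2(\rho).
\]
After multiplying $v$ and $e_2$ by a small constant, we have $e_1<1$ and
$\Phi_0'>0$. Also, $\Phi_0(0)>0$. Hence
\[
f(\nu)=\frac2\pi\Bigl(\Phi_0(0)+\nu\int_0^{\pi/2}\Phi_0'(\nu\sin\alpha)\,
d\alpha\Bigr)
\]
is smooth and positive on $[0,1]$. By Schl\"omilch's inversion formula
\cite[\S11.81]{WW27}, $\Phi_0(\rho)=\int_0^{\pi/2}f(\rho\sin\alpha)\,d\alpha$.

Choose a smooth $X$ on $(-1,1)$, with $X(0)=0$ and $X'>0$, such that $X'=f$ on
$[0,\max E]$, $X'\ge f$ on $[0,1)$, and $X'=(1-\nu^2)^{-1}$ near $\pm1$. Then
$u_0=(X^{-1})^2-1$ satisfies {\bf H1} and {\bf H2}. Its function $\Phi$ satisfies
$\Phi\ge\Phi_0$ on $[0,1)$, with equality on $E$. The function
\[
\psi=\varphi_++m=\eta\,(\Phi-\Phi_0+e_2)(\rho)
\]
satisfies $0\le\psi<\varphi$ and vanishes exactly on $\operatorname{supp}v$. By
\eqref{exV} and \eqref{EL}, it is the minimizer. The bands are the components of
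$(0,1)\setminus\operatorname{supp}v$.
\end{proof}

\section{Smooth representation of the minimizer}\label{sec3}

In this section, we prove parts (a) and (b) of Theorem \ref{t2}. Fix
$\alpha\in(0,1)$. Constants may depend on $\alpha$, and are uniform for $p$ in
bounded subsets of $\cP$. We drop the index $p$.

\subsection{A gradient bound}

\begin{lem}\label{lip}
If $\alpha\le\Re z\le2$ and $0<\Im z\le1$, then
$|\omega(z)|\le C\log(4/|z-1|)$.
\end{lem}

\begin{proof}
We have $-\varphi_+\le m\le\varphi_-$, so $m$ is bounded in $L^1(0,1)$ and in
$L^\infty(\alpha/4,1)$. It follows from \eqref{Vomega} that, for
$\alpha/2\le\Re z\le2$ and $0<\Im z\le1$,
\begin{equation}\label{crude}
|\Im\omega(z)|\le C,\qquad
|\omega(z)|\le C\log\bigl(4/\operatorname{dist}(z,[-1,1])\bigr).
\end{equation}

Let $\eta\in[\alpha,1)$ and $d=\min(\alpha,1-\eta)/4$. By Lemma \ref{data}(a),
$\varphi_\pm$ are Lipschitz on $[\eta-2d,\eta+2d]$, with a constant $M\le C/d$.
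For $0<h<d$, let $U=V(\cdot+h)-V$. If $U(\xi)>0$ with
$\xi\in[\eta-d,\eta+d]$, then $V(\xi+h)>0$ or $V(\xi)<0$. For almost all such
$\xi$, \eqref{EL} gives $m(\xi+h)=-\varphi_+(\xi+h)$ or $m(\xi)=\varphi_-(\xi)$.
In both cases,
\[
m(\xi+h)-m(\xi)\le Mh .
\]
Similarly, $m(\xi+h)-m(\xi)\ge-Mh$ almost everywhere on $\{U<0\}$.

In the disc $B(\eta,d)$, the function $|U|+Mh|y|$ is therefore subharmonic on
$\{U\ne0\}$. At a zero of $U$, it satisfies the sub-mean value inequality because
$|y|$ does. So it is subharmonic in the whole disc. We apply the sub-mean value
inequality, divide by $h$, let $h\to0$, and use \eqref{crude}, to get
\[
\sup_{B(\eta,d/2)\cap\C_+}|\Re\omega|\le
\frac C{d^2}\int_{B(\eta,2d)\cap\C_+}|\omega|+C\le C\log(1/d).
\]
This proves the lemma in the discs $B(\eta,d/2)$. At all other points of the
region, $\operatorname{dist}(z,[-1,1])\ge c|z-1|$, and \eqref{crude} suffices.
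\end{proof}

\subsection{Proof of Theorem \ref{t2}(a)}

By Lemma \ref{data}(a), $\varphi_+=\varphi/2+\rho\kappa$, where $\varphi$ and
$\kappa$ extend smoothly to $(0,\infty)$, with $\varphi>0$. Take almost analytic
extensions $\tilde\varphi,\tilde\kappa$ of these functions from $[\alpha,2]$ (see
\cite[Theorem 3.6]{Z12}). Choose a thin rectangle
$O=(\alpha,2)\times(-y_0,y_0)$ on which $|\tilde\varphi|$ is bounded below. On
$O\cap\C_+$, define
\begin{equation}\label{zeta}
\zeta=\frac\pi{\tilde\varphi}\Bigl(\omega+\tilde\kappa\sqrt{z^2-1}\Bigr),\qquad
Y=\sqrt{z^2-1}\,\sinh\zeta .
\end{equation}
By Lemma \ref{lip}, $|\cosh\zeta|+|Y|\le C|z-1|^{-C}$.

We claim that $Y$ has real boundary values almost everywhere. This is clear on
$(1,2)$. On $(\alpha,1)$, the boundary values are
\[
\sqrt{z^2-1}=i\rho,\qquad
\zeta=\frac{\pi V'}\varphi+i\Bigl(\frac{\pi\psi}\varphi-\frac\pi2\Bigr).
\]
Since $V'=0$ almost everywhere on $\{V=0\}$, it follows from \eqref{EL} that
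\begin{equation}\label{dich}
V'=0\quad\text{or}\quad\psi\in\{0,\varphi\},\qquad\text{a.e.\ on }(0,1).
\end{equation}
Hence $\sinh\zeta$ is purely imaginary, and the boundary value of $Y$ is the real
function \eqref{Y}.

Extend $Y$ to $O$ by $Y(\bar z)=\overline{Y(z)}$. It is locally bounded in
$O\setminus\{1\}$, and its boundary values from the two sides of the axis agree.
So its distributional $\bar\partial$-derivative in $O\setminus\{1\}$ is the
function $\Xi$ obtained by differentiating off the axis. In $\C_+$, every term of
$\Xi$ contains a factor $\bar\partial\tilde\varphi$ or $\bar\partial\tilde\kappa$.
The other factors, and their derivatives, grow at most like powers of $1/y$.
Thus $\Xi$ extends to a $C^\infty$ function on $O$ that vanishes to infinite order
on $\R$, with uniform bounds on each derivative.

Let $O'$ be a smaller rectangle that contains $1$. The Cauchy transform of a
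cut-off of $\Xi$ is a function $Y^1$, uniformly bounded in each $C^l(O')$, with
$\bar\partial Y^1=\Xi$ in $O'$. The difference $Y-Y^1$ is holomorphic in
$O'\setminus\{1\}$ and has at most a pole at $1$. Now
$|m|\le\max(\varphi_+,\varphi_-)$, which tends to $\varphi(1)/2$ at $1$. Hence,
as $\eta\downarrow1$,
\[
|\omega(\eta)|\le\Bigl(\frac{\varphi(1)}{2\pi}+o(1)\Bigr)\log\frac1{\eta-1},
\qquad\text{and so}\qquad|Y(\eta)|\le(\eta-1)^{-o(1)} .
\]
The singularity is therefore removable. By the maximum principle and Cauchy's
estimates for $Y-Y^1$, the function $Y$ is almost analytic in $O$, with locally
uniform bounds on all its derivatives. By \eqref{far}, $Y(z)$ is continuous in
$p$ for non-real $z$. Together with these bounds, this gives continuity in
$C^\infty(O)$. Since $\alpha$ is arbitrary, we obtain $Y_p$ on $(0,1]$.

By \eqref{Y} and \eqref{dich}, we have, almost everywhere,
\[
\psi=0\ \text{ if }Y\ge\rho,\qquad
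\psi=\frac\varphi\pi\arccos\frac Y\rho\ \text{ if }|Y|<\rho,\qquad
\psi=\varphi\ \text{ if }Y\le-\rho .
\]
These formulas define a continuous version of $\psi$, for which
$I=\{|Y|<\rho\}=\{Z>0\}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t2}(b)}

Take $\alpha<\eta_0$, and note that $\sigma Y_{p_0}(\eta_0)=\rho(\eta_0)$. Set
\[
\chi=\sigma\tilde\kappa\sqrt{z^2-1}+\frac i2\tilde\varphi,
\qquad\text{so that}\qquad
\frac{\pi w}{\tilde\varphi}=\sigma\zeta+\frac{i\pi}2 .
\]
The boundary value of $w$ is $V'+i\psi$ if $\sigma=1$, and $-V'+i(\varphi-\psi)$
if $\sigma=-1$. By \eqref{zeta},
\[
\cosh(\pi w/\tilde\varphi)=\sigma Y/\sqrt{1-z^2}.
\]
The right-hand side is close to $1$ on a small disc $B$, for all $p$ near $p_0$.
On the connected set $B\cap\C_+$, the function $\pi w/\tilde\varphi$ therefore
stays close to a single point of $2\pi i\mathbb Z$. This point is $0$, because
the imaginary part of the boundary values lies in $[0,\pi]$. It follows that
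\[
w^2=(\tilde\varphi/\pi)^2\,\Theta\bigl(\sigma Y/\sqrt{1-z^2}\bigr),
\qquad\Theta(s)=(\operatorname{arcosh}s)^2 .
\]
The function $\Theta$ is holomorphic near $s=1$, is real on the real axis, and has
a simple zero at $1$. Since $Z=(\rho-\sigma Y)(\rho+\sigma Y)$, all the assertions
about $w^2$ follow.

As $w$ is continuous in $B\cap\C_+$ and $w^2$ is continuous up to the axis, $w$
extends continuously to $B\cap\R$. Finally, $\Im w<\varphi$ on $B\cap\R$. So
$\Im w>0$ implies $0<\psi<\varphi$, and hence $V=0$. This proves \eqref{w}.
\hfill$\Box$

\section{Lower bound for the difference of two minimizers}\label{sec4}

In this section, we prove Theorem \ref{t2}(c). Let $p\ne q$ and $D=V_p-V_q$.

\subsection{The number of sign changes}

\begin{lem}\label{signs}
There is a non-zero real polynomial $\Pi$, of degree less than $2n$, such that
$\Pi D\ge0$ on $\R$.
\end{lem}

\begin{proof}
By Lemma \ref{sub} and the maximum principle, every component of
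$\{z\in\C:D(z)\ne0\}$ is unbounded. Near infinity, $D$ is the real part of a
holomorphic function with a pole of order $j$, where $1\le j\le n$. In a suitable
coordinate, this function is the $j$-th power. So $\{D\ne0\}$ has exactly $2j$
components in a suitable neighborhood of infinity. It therefore has at most $2n$
components in $\C$.

Let $\xi_1<\dots<\xi_l$ be real points at which the sign of $D$ strictly
alternates. We claim that they lie in different components. Otherwise, two of
them, $\xi_a<\xi_b$, are joined by a path in one component, and $b\ge a+2$. Since
$D(\bar z)=D(z)$, we may fold this path into $\overline{\C}_+$. Together with its
mirror image, it forms a closed curve with winding number $\pm1$ around
$\xi_{a+1}$. The component of $\xi_{a+1}$ does not meet this curve, as $D$ has
the opposite sign on it. So this component is bounded, which is impossible.

Thus $l\le2n$. There are consequently fewer than $2n$ points that divide $\R$
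into intervals on which $D$ is alternately non-negative and non-positive. We take
for $\Pi$ a polynomial with simple zeros at these points and the appropriate
sign.
\end{proof}

\subsection{Proof of Theorem \ref{t2}(c)}

Let $A\ge2$, and normalize $\Pi$ by $\max_{[A,2A]}|\Pi|=1$. We rescale to $[1,2]$
and use the compactness of the unit spheres of finite-dimensional spaces of
polynomials. This gives a constant $c_1>0$, independent of $A$, such that
\[
\int_A^{2A}|\Pi|\,|p-q|\,d\xi\ge c_1A\,\|p-q\| .
\]
By \eqref{far}, $\int_A^{2A}|\Pi|\,|D-(p-q)|\,d\xi\le C\|p-q\|$. We can therefore
fix $A$, independently of $p$ and $q$, so that
\begin{equation}\label{low}
\int_A^{2A}\Pi D\,d\xi\ge\|p-q\| .
\end{equation}

Let $z_0=\eta+i\delta$, and consider the rational function
\[
r(z)=\frac{\Pi(z)}{\bigl((z-z_0)(z-\bar z_0)\bigr)^{2n+1}} .
\]
It is real on $\R$, and $rD\ge0$ there. By \eqref{low},
$\int_\R rD\,d\xi\ge c\|p-q\|$.

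Up to an imaginary constant,
\[
F(z)=(p-q)(z)-\frac1\pi\int_{-1}^1\log(z-\mu)\,(m_p-m_q)(\mu)\,d\mu .
\]
So $F$ is continuous on $\overline{\C}_+$, and $rF=O(|z|^{-2})$ at infinity. The
only pole of $r$ in $\C_+$ is $z_0$. By Cauchy's theorem,
\[
\int_\R rD\,d\xi=\Re\int_\R rF\,d\xi=\Re\oint_{|z-z_0|=\delta/2}rF\,dz .
\]
On this circle, $|\Pi|\le C$ and $|r|\le C\delta^{-4n-2}$. The last integral is
thus at most $C\delta^{-4n-1}\max|F|$, and \eqref{two} follows. \hfill$\Box$

\appendix
\section{Appendix}

We use two classical identities for the logarithmic kernel. For odd $j$,
\begin{equation}\label{cheb}
-L(T_j/\rho)=T_j/j\qquad\text{on }[-1,1].
\end{equation}
For $0<b\le1$ and $k_b(\eta)=\eta\,(b^2-\eta^2)^{-1/2}\,1_{\{\eta<b\}}$,
\begin{equation}\label{kb}
-Lk_b(\eta)=\eta-\sqrt{(\eta^2-b^2)_+}\,,\qquad\eta>0 .
\end{equation}

By {\bf H1} and {\bf H2}, $\nu(x)=\operatorname{sgn}(x)\sqrt{1+u_0(x)}$ is a
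diffeomorphism from $\R$ onto $(-1,1)$ with bounded derivative. Let $X$ be its
inverse, so that $\inf X'>0$. Set
\[
\Phi(r)=\int_0^{\pi/2}X'(r\sin\alpha)\,d\alpha\quad(|r|<1),\qquad
b(x)=\sqrt{-u_0(x)} .
\]

\begin{lem}\label{data}
Assume {\bf H1} and {\bf H2}.
\begin{itemize}
\item[\textnormal{(a)}] We have $\varphi_\pm(\eta)=\eta\,\Phi(\pm\rho)$. The
functions $\varphi$ and $\kappa=(\varphi_+-\varphi_-)/(2\rho)$ extend smoothly to
$(0,\infty)$, with $\varphi>0$.
\item[\textnormal{(b)}] We have $\varphi\in L^{3/2}(0,1)$ and
$\theta=-L\varphi_+$.
\item[\textnormal{(c)}] If $p=p_{a,0}$, then $V_p=0$ and $0<\psi_p<\varphi$ on
$(0,b(a))$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Since $-u_0-\eta^2=\rho^2-\nu^2$, the substitution $x=X(\pm\rho\sin\alpha)$
gives the formula. The functions $\Phi(\rho)+\Phi(-\rho)$ and
$(\Phi(\rho)-\Phi(-\rho))/\rho$ are smooth and even. By Whitney's theorem
\cite{W43}, they are smooth functions of $\rho^2=1-\eta^2$.

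(b) We have $\varphi=\int_\R k_{b(x)}\,dx$ and $\|k_b\|_{L^{3/2}}=Cb^{2/3}$. So
$\varphi\in L^{3/2}$, by {\bf H2} and Minkowski's inequality. As
$\varphi_+=\int_0^\infty k_{b(x)}\,dx$, formula \eqref{kb} gives
\[
-L\varphi_+(\eta)=\int_0^\infty
\Bigl(\eta-\sqrt{(\eta^2+u_0(x))_+}\Bigr)dx=\theta(\eta).
\]

(c) Let $\psi=\int_a^\infty k_{b(x)}\,dx$. By (b) and \eqref{kb},
\[
a\eta-\theta(\eta)-L\psi(\eta)=\int_0^a\sqrt{(\eta^2+u_0(x))_+}\,dx .
\]
For $\eta<b(a)$, this expression vanishes and $0<\psi<\varphi$. For $\eta>b(a)$,
it has the sign of $a$. Moreover, $\psi=0$ there if $a>0$, and $\psi=\varphi$
there if $a<0$. So $\psi$ satisfies \eqref{EL}, and $\psi=\psi_p$.
\end{proof}

\begin{thebibliography}{DKM98}

\bibitem[BGG17]{BGG17} {\sc Borodin, A., Gorin, V. and Guionnet, A.} (2017),
Gaussian asymptotics of discrete $\beta$-ensembles, {\it Publ. Math. IH\'ES},
{\bf 125}, 1--78.

\bibitem[CF24]{CF24} {\sc Colombo, G. and Figalli, A.} (2024), Generic regularity
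of equilibrium measures for the logarithmic potential with external fields,
{\it Preprint}.

\bibitem[DKM98]{DKM98} {\sc Deift, P., Kriecherbauer, T. and McLaughlin, K.T.-R.}
(1998), New results on the equilibrium measure for logarithmic potentials in the
presence of an external field, {\it J. Approx. Theory}, {\bf 95}, 388--475.

\bibitem[DVZ97]{DVZ97} {\sc Deift, P., Venakides, S. and Zhou, X.} (1997), New
results in small dispersion KdV by an extension of the steepest descent method
for Riemann--Hilbert problems, {\it Int. Math. Res. Not.}, no.~6, 285--299.

\bibitem[FR21]{FR21} {\sc Fern\'andez-Real, X. and Ros-Oton, X.} (2021), Free
boundary regularity for almost every solution to the Signorini problem,
{\it Arch. Ration. Mech. Anal.}, {\bf 240}, 419--466.

\bibitem[FRS20]{FRS20} {\sc Figalli, A., Ros-Oton, X. and Serra, J.} (2020),
Generic regularity of free boundaries for the obstacle problem,
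{\it Publ. Math. IH\'ES}, {\bf 132}, 181--292.

\bibitem[FFM80]{FFM80} {\sc Flaschka, H., Forest, M.G. and McLaughlin, D.W.}
(1980), Multiphase averaging and the inverse spectral solution of the
Korteweg--de Vries equation, {\it Comm. Pure Appl. Math.}, {\bf 33}, 739--784.

\bibitem[GT02]{GT02} {\sc Grava, T. and Tian, F.-R.} (2002), The generation,
propagation, and extinction of multiphases in the KdV zero-dispersion limit,
{\it Comm. Pure Appl. Math.}, {\bf 55}, 1569--1639.

\bibitem[K00]{K00} {\sc Kuijlaars, A.B.J.} (2000), On the finite-gap ansatz in
the continuum limit of the Toda lattice, {\it Duke Math. J.}, {\bf 104},
433--462.

\bibitem[KM00]{KM00} {\sc Kuijlaars, A.B.J. and McLaughlin, K.T.-R.} (2000),
Generic behavior of the density of states in random matrix theory and equilibrium
problems in the presence of real analytic external fields,
{\it Comm. Pure Appl. Math.}, {\bf 53}, 736--785.

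\bibitem[LL83]{LL83} {\sc Lax, P.D. and Levermore, C.D.} (1983), The small
dispersion limit of the Korteweg--de Vries equation I, II, III,
{\it Comm. Pure Appl. Math.}, {\bf 36}, 253--290, 571--593, 809--829.

\bibitem[S73]{S73} {\sc Schaeffer, D.G.} (1973), A regularity theorem for
conservation laws, {\it Adv. Math.}, {\bf 11}, 368--386.

\bibitem[T93]{T93} {\sc Tian, F.-R.} (1993), Oscillations of the zero dispersion
limit of the Korteweg--de Vries equation, {\it Comm. Pure Appl. Math.},
{\bf 46}, 1093--1129.

\bibitem[W43]{W43} {\sc Whitney, H.} (1943), Differentiable even functions,
{\it Duke Math. J.}, {\bf 10}, 159--160.

\bibitem[WW27]{WW27} {\sc Whittaker, E.T. and Watson, G.N.} (1927),
{\it A Course of Modern Analysis}, Fourth Edition, Cambridge University Press.

\bibitem[Z12]{Z12} {\sc Zworski, M.} (2012), {\it Semiclassical Analysis},
American Mathematical Society.

\end{thebibliography}
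\end{document}
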